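# Isometric embedding of the hyperbolic plane in ℝ⁴ and isometric immersion of hyperbolic n-space in ℝ²ⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hyperbolic plane, and more generally every Cartan–Hadamard surface, has a proper $C^\infty$ isometric embedding in $\mathbb R^4$. We also prove that hyperbolic $n$-space has a $C^\infty$ isometric immersion into every ball of $\mathbb R^{2n}$.

## 1. Introduction

Hilbert proved that $\mathbb H^2$ has no smooth isometric immersion in $\mathbb R^3$. The best published existence results known to me are the following.

* $\mathbb H^2$ embeds in $\mathbb R^6$ (Blanuša [1]) and immerses in $\mathbb R^5$ (Rozendorn [12]).
* $\mathbb H^n$ immerses in $\mathbb R^{4n-3}$ (Henke [5]) and embeds properly in $\mathbb R^{6n-6}$ (Henke–Nettekoven [6]).
* Compact parts of $\mathbb H^2$ immerse in $\mathbb R^4$ (Poznyak [11]). The whole plane has a non-smooth, piecewise analytic immersion there (Sabitov [13]).

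Whether $\mathbb H^2$ immerses smoothly in $\mathbb R^4$, and whether it embeds in $\mathbb R^5$, are recorded as open problems in [8].

**Theorem A.** Every smooth, complete, simply connected surface of nonpositive curvature, in particular $\mathbb H^2$, has a proper $C^\infty$ isometric embedding in $\mathbb R^4$.

**Theorem B.** For every $n\ge2$, $\mathbb H^n$ has a $C^\infty$ isometric immersion into any given ball of $\mathbb R^{2n}$.

The dimension in Theorem A is optimal by Hilbert's theorem. The dimension in Theorem B is optimal for bounded immersions by Jorge–Koutroufiotis [7]. The preprint [14] asserts that $\mathbb H^n$ has no isometric immersion at all in $\mathbb R^{2n-1}$. Granting that, $2n$ is exactly the immersion dimension of $\mathbb H^n$. Our proofs do not use [7] or [14].

**Corollary.** $\mathbb H^n$ has a proper smooth isometric embedding in $\mathbb R^{4n-4}$.

Indeed, write its metric as $dt^2+e^{2t}\sum dx_i^2$. The map $(t,x)\mapsto((t,x_i))_i$ embeds it properly and isometrically in the product of $n-1$ planes with metric $dt^2/(n-1)+e^{2t}dx^2$. Apply Theorem A to each factor.

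I recall, but cannot verify, a 2026 announcement by OpenAI that closed surfaces immerse isometrically in $\mathbb R^4$. Passing to universal covers would give a non-injective immersion of $\mathbb H^2$. It would give neither Theorem A nor Theorem B for $n\ge3$.

**Method.** Clelland, Ivey, Tehseen and Vassiliou [2] solve embedding problems by finding situations in which the system reduces to ordinary differential equations along characteristics, and then superposing solutions. Their criterion, Darboux integrability, fails for $\mathbb H^2$ in $\mathbb R^3$. In $\mathbb R^4$ the *linearized* system, like their systems, reduces to ordinary differential equations, even with prescribed supports (Lemma 2). This lets us continue and join solutions exactly. For Theorem B we join and superpose extrinsically symmetric solutions, analogous to those in [2, §3.5], each depending on an arbitrary plane curve.

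We also use the oscillations of Nash [10] and Gromov [3, §3.1], the two-frequency maps of [1, 12], and Nash–Moser iteration [4, 9].

## 2. Correcting approximate solutions

All maps are smooth unless stated otherwise. Let $Z=[a,b]\times S^1$, with coordinates $(t,x)$ and $S^1=\mathbb R/2\pi\mathbb Z$. On a neighbourhood of $Z$ fix a metric
$$g=A^2dt^2+G^2dx^2,\qquad A>0,\quad G>0,\quad G_t>0.$$
A map $f:Z\to\mathbb R^4$ is a **subsolution** if $|f_x|=G$, $f_t\cdot f_x=0$ and $|f_t|<A$. Subsolutions and isometric maps both satisfy
$$f_t\cdot f_x=0,\qquad f_t\cdot f_{xx}=-GG_t\ne0. \tag{1}$$
Hence they are immersions, and $P=\{f_x,f_{xx}\}^\perp$ is a plane.

A map $F$ is **regular** if $F_t,F_x,F_{tt},F_{xx}$ are linearly independent. We then write
$$2F_{xt}=pF_{xx}+qF_{tt}+p_0F_x+q_0F_t,\qquad \mu=q_t-pq_x-p_0q-q_0.$$
A circle $t=\text{const}$ is **absorbing** if, at all its points, $F$ is regular and $(1-pq)\mu\neq0$.

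Let $\|\cdot\|_k$ be the $C^k$ norm. Families are indexed by a sequence $\varepsilon\to0$. The symbol $C_k$ denotes a quantity bounded by a power of $1/\varepsilon$ that may depend on $k$. A family $u$ is **moderate** if $\|u\|_k\le C_k$ for all $k$. It is **negligible** if $\|u\|_k=O(\varepsilon^m)$ for all $k,m$.

Let $E_1$ be the space of vector-valued functions on $Z$ that vanish to infinite order on $t=a$. Let $E_2$ consist of those that do so on both boundary circles. Both spaces have smoothing operators $S_N$ with
$$\|S_Nu\|_l\le CN^{l-k}\|u\|_k,\qquad \|u-S_Nu\|_k\le CN^{k-l}\|u\|_l\qquad(k\le l).$$
To construct them, first extend across $t=b$ in the case of $E_1$, and split by a partition of unity. Convolve each piece with a rescaled Schwartz kernel that has vanishing higher moments and is supported in $t\ge0$ or in $t\le0$. Then cut off.

**Lemma 1.** Let $Q(F)$ be a list of some of the products $F_x\cdot F_x$, $F_x\cdot F_t$, $F_t\cdot F_t$. Let $E$ be $E_1$ or $E_2$, and let $F^\varepsilon$ be moderate. Suppose that for some $d$, all small $\varepsilon$, and all $v,h\in E$ with $\|v\|_d\le\varepsilon^d$, there is $w\in E$ with $DQ(F^\varepsilon+v)w=h$ and
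$$\|w\|_k\le C_k\big(\|h\|_{k+d}+\|v\|_{k+d}\|h\|_d\big)\qquad(k\ge0). \tag{2}$$
Let $R^\varepsilon\in E$ be negligible and let $l>d$. Then for small $\varepsilon$ there is $v\in E$ with $\|v\|_l\le\varepsilon^l$ and $Q(F^\varepsilon+v)=Q(F^\varepsilon)+R^\varepsilon$.

*Proof.* Put $N_i=N_0^{(3/2)^i}$, $v_0=0$ and $R_i=Q(F^\varepsilon)+R^\varepsilon-Q(F^\varepsilon+v_i)$. Let $w_i$ solve the linear equation for $(v_i,R_i)$, and set $v_{i+1}=v_i+S_{N_i}w_i$. Since $Q$ is quadratic,
$$R_{i+1}=DQ(F^\varepsilon+v_i)(w_i-S_{N_i}w_i)-Q(S_{N_i}w_i).$$
Put $B_{i,k}=1+\|v_i\|_k$. As long as $\|v_i\|_l\le\varepsilon^l$, estimate (2) gives $\|w_i\|_k\le C_kB_{i,k+d+1}$ and $\|w_i\|_0\le C_0\|R_i\|_d$. Thus, for $k\ge2d+2$,
$$
\begin{aligned}
B_{i+1,k}&\le C_kN_i^{d+1}B_{i,k},\\
\|R_{i+1}\|_d&\le C_kN_i^{2d+2-k}B_{i,k}+C_0N_i^{2d+2}\|R_i\|_d^2.
\end{aligned}\tag{3}
$$
Fix $m=4d+8+l$ and $K=2m+4d+8$. Let $N_0$ be a power of $1/\varepsilon$ that exceeds $\varepsilon^{-l}$ and the finitely many constants occurring for $k\le K$. For small $\varepsilon$ we have $\|R_0\|_d\le N_0^{-m}$. Induction using (3) gives
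$$B_{i,K}\le N_i^{2d+4},\qquad \|R_i\|_d\le N_i^{-m},\qquad \|v_{i+1}-v_i\|_l\le N_i^{l+1-m}.$$
The last inequality keeps $\|v_i\|_l\le\varepsilon^l$.

Now fix $\varepsilon$. For each $k$ we eventually have $C_k\le N_i$, so $B_{i,k}=O(N_i^{2d+4})$. If $\|R_i\|_d=O(N_i^{-s})$ with $s\ge m$, then (3) with large $k$ improves $s$ to $(4s-4d-4)/3\ge s+1$. So this bound holds for every $s$. Since $\|v_{i+1}-v_i\|_k\le C_kN_i^k\|R_i\|_d$, the $v_i$ converge in every $C^k$ to a solution. ∎

For $Q(f)=(|f_x|^2,f_x\cdot f_t)$, the linearized system has the form
$$f_x\cdot w_x=h_0,\qquad f_x\cdot w_t+f_t\cdot w_x=h_1. \tag{4}$$
If $Q(f)=(G^2,0)$ and $w=\xi f_x+\eta f_t$, it becomes
$$G(G\xi)_x+GG_t\eta=h_0,\qquad G^2\xi_t+|f_t|^2\eta_x=h_1. \tag{5}$$
Eliminating $\eta$ gives a forward parabolic equation
$$\xi_t=c_2\xi_{xx}+c_1\xi_x+c_0\xi+h,\qquad c_2=|f_t|^2/(GG_t)>0. \tag{6}$$
In particular, if $h_0(a,\cdot)=0$, then (4) has a solution on $Z$ with $w(a,\cdot)=0$.

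**Lemma 2.** A moderate family satisfies the hypothesis of Lemma 1 in each of the following cases.

1. $Q$ is the whole induced metric, $E=E_1$, $|\det(F_t,F_x,F_{tt},F_{xx})|$ has a uniform positive lower bound, and $p_x,p_0$ are uniformly bounded. We may take $E=E_2$ if, in addition, on some interior annulus $J\times S^1$ the family is independent of $\varepsilon$ and all circles are absorbing.
2. $Q(f)=(|f_x|^2,f_x\cdot f_t)$, $E=E_1$, $Q(f)-(G^2,0)$ is negligible, and $|f_t|^{\pm1}$ and $\partial_x|f_t|$ are uniformly bounded.
3. $Q$ and $E$ are as in case 2, $f$ is independent of $\varepsilon$, $Q(f)-(G^2,0)\in E_1$, and $b-a$ is small enough.

*Proof.* The coefficients below are those of the map perturbed by $v$. They are rational functions of a jet of fixed order $r$, with denominators bounded away from zero. For large $d$ and $\|v\|_d\le\varepsilon^d$, they differ by $o(1)$ in $C^1$ from their values at $v=0$. Their $C^k$ norms are at most $C_k(1+\|v\|_{k+r})$. We estimate products by the interpolation inequality
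$$\|u\|_j\|h\|_{k-j}\le C(\|u\|_k\|h\|_0+\|u\|_0\|h\|_k),$$
which also holds with Sobolev norms on $h$.

*Case 1.* We must solve $F_x\cdot w_x=h_1$, $F_t\cdot w_t=h_2$ and $F_x\cdot w_t+F_t\cdot w_x=h_3$. Given functions $X,Y$, define $w$ by
$$w\cdot F_x=X,\quad w\cdot F_t=Y,\quad w\cdot F_{xx}=X_x-h_1,\quad w\cdot F_{tt}=Y_t-h_2.$$
The first two equations then hold, and the third becomes
$$(X_t-pX_x-p_0X)+(Y_x-qY_t-q_0Y)=h_3-ph_1-qh_2=:h. \tag{7}$$
Take $Y=0$ and integrate along the characteristics $\dot x=-p$, starting from $X(a,\cdot)=0$.

The derivative $\partial_t^i\partial_x^jX$ satisfies the same transport equation, with $p_0$ replaced by the uniformly bounded function $p_0+jp_x$. The derivatives of $X$ in its source are those of lower total order and, if $i>0$, $\partial_t^{i-1}\partial_x^{j+1}X$. Induction on $i+j$, and then on $i$, gives
$$\|X\|_k\le C_k(\|h\|_k+\|v\|_{k+r+1}\|h\|_0).$$
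This proves (2) for $E_1$.

For $E_2$, solve forward from $a$ and backward from $b$, and join the two solutions by a cutoff inside $J$. The remaining error in (7) is supported in $J\times S^1$. For a pair of the form $(X,Y)=(qY,Y)$, the left side of (7) is
$$(1-pq)Y_x+\mu Y.$$
Since $\mu/(1-pq)$ never vanishes, variation of constants inverts this operator on each circle of $J\times S^1$. The inverse preserves supports in $t$, and differentiating the equation gives estimates of the form (2). This removes the error.

*Cases 2 and 3.* Put $w=\xi f_x+\eta e$, where $e$ is the component of $f_t$ orthogonal to $f_x$. As $e\cdot f_x=0$, the first equation of (4) determines $\eta$ algebraically, and the second contains no $\eta_t$. We again obtain an equation of the form (6).

In case 2 its coefficients differ by $o(1)$ from those computed from (5). So they are uniformly bounded and $c_2$ has a uniform positive lower bound. In case 3 the same holds by continuity from $t=a$.

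Solve with zero initial value. Multiplying by $\xi-\xi_{xx}$ and applying Gronwall's inequality gives $[\xi]_0\le C\|h\|_{L^2(Z)}$ uniformly, where
$$[\xi]_k=\|\xi\|_{H^k(Z)}+\|\xi_x\|_{H^k(Z)}+\|\xi_{xx}\|_{H^k(Z)}.$$
All derivatives of $\xi$ vanish on $t=a$, so the same estimate applies to the differentiated equation:
$$[\xi]_k\le C_k\Big(\|h\|_{H^k}+\sum_{j=1}^k(1+\|v\|_{j+r})[\xi]_{k-j}\Big).$$
Induction, interpolation and Sobolev embedding give (2). ∎

## 3. From subsolutions to isometric maps

**Proposition 3.** Let $f$ be a subsolution on $Z$. Let $F^-$ be regular and isometric near $t=a$, with $F^-(a,\cdot)=f(a,\cdot)$.

**(i)** There are regular isometric maps $F^\varepsilon$ on $Z$ that agree with $F^-$ to infinite order on $t=a$, such that $\partial_x^jF^\varepsilon\to\partial_x^jf$ uniformly for $j=0,1,2$.

**(ii)** Let also $F^+$ be regular and isometric near $t=b$, with $F^+(b,\cdot)=f(b,\cdot)$. Assume:

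* (a) $f_t,f_x,f_{xx},f_{xt}$ are independent on $t=b$.
* (b) The bundle $P$ of $f$ has an orthonormal frame $\nu_1,\nu_2$ such that, on the respective boundary circles, the $P$-component of $F_t^\pm$ is a positive multiple of $\nu_1$, and $F^\pm_{tt}\cdot\nu_2>0$.
* (c) Either $t=a$ is absorbing for $F^-$, or $t=b$ is absorbing for $F^+$.

Then for every small $\delta>0$ there is an isometric map on $[a-2\delta,b+2\delta]\times S^1$ that equals $F^-$ for $t\le a-\delta$ and $F^+$ for $t\ge b+\delta$. It lies within $\delta$ of the concatenation of $F^-,f,F^+$.

*Proof.* The bundle $P$ is orientable, hence trivial. So in (i) we may choose a frame satisfying (b) on $t=a$.

**Step 1: an evolution equation.** Let $\gamma$ be a curve that is $C^2$-close to $f(t,\cdot)$, and let $\mathbf k$ be the component of $\gamma_{xx}$ orthogonal to $\gamma_x$. Carry the frame to $\{\gamma_x,\gamma_{xx}\}^\perp$ by projection and orthonormalization. For $z\in\mathbb C$ put $\nu(z)=\operatorname{Re}z\,\nu_1+\operatorname{Im}z\,\nu_2$, and define
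$$V_0[\gamma]=-GG_t\,\mathbf k/|\mathbf k|^2,\qquad \rho=\sqrt{A^2-|V_0|^2},\qquad V[\gamma,z]=V_0+\rho\,\nu(z).$$
By (1) and $|f_t|<A$, we have $\rho>0$ and $f_t=V[f,z_0]$ with $|z_0|<1$. The function $V$ is smooth in $(t,x,\gamma_x,\gamma_{xx},z)$, and
$$V\cdot\gamma_x=0,\qquad V\cdot\gamma_{xx}=-GG_t,\qquad |V[\gamma,e^{i\theta}]|=A. \tag{8}$$
Near the respective boundary circles, $F^\pm_t=V[F^\pm,e^{i\theta^\pm}]$, with $\theta^\pm=0$ on those circles. Every map $\gamma(t,x)$ satisfies
$$\partial_t(|\gamma_x|^2-G^2)=2\partial_x(\gamma_t\cdot\gamma_x)-2(\gamma_t\cdot\gamma_{xx}+GG_t). \tag{9}$$
Thus a solution of $\gamma_t=V[\gamma,e^{i\theta}]$ that starts at $f(a,\cdot)$ is isometric. We first solve this equation formally.

**Step 2: the interior series.** For $|z|<1$ put $\Theta(z,\tau)=\tau+2\arg(1+ze^{-i\tau})$. Then $|\Theta-\tau|<\pi$ and $\Theta_\tau>0$. The function $e^{i\Theta}=(e^{i\tau}+z)/(1+\bar ze^{i\tau})$ has $\tau$-mean $z$.

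We will substitute $\tau=(t-a)/\varepsilon$, with $(b-a)/\varepsilon\in2\pi\mathbb Z$. We seek formal series
$$U=f+\sum_{j\ge1}\varepsilon^jU_j(t,x,\tau),\qquad z=\sum_{j\ge0}\varepsilon^jz_j(t,x),$$
with $U_j$ of period $2\pi$ in $\tau$, such that
$$U_\tau=\varepsilon\big(V[U,e^{i\Theta(z,\tau)}]-U_t\big). \tag{10}$$
This determines $U_{j+1}$ up to its mean $u_{j+1}(t,x)$, provided the coefficient of $\varepsilon^j$ in the bracket has mean zero. That is true for $j=0$. For $j\ge1$ the condition is
$$\partial_tu_j-D_\gamma V[f,z_0]u_j-\rho\,\nu(z_j)=\text{known terms}.$$
The unknown $z_j$ takes care of the $P$-component. By the linearization of (8), the other two components prescribe
$$f_x\cdot\partial_tu_j+f_t\cdot\partial_xu_j\qquad\text{and}\qquad f_{xx}\cdot\partial_tu_j+f_t\cdot\partial_x^2u_j.$$
The $x$-derivative of the first expression, minus the second, is $\partial_t(f_x\cdot\partial_xu_j)$. After subtracting an extension of the initial value, the system is therefore (4) with $h_0(a,\cdot)=0$. So it is solvable with **any** prescribed $u_j(a,\cdot)$.

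**Step 3: matching the ends.** Let $\chi(\tau)$ be nondecreasing, equal to $0$ for $\tau\le1$ and to $1$ for $\tau\ge2$. For $t$ near $a$ and $0\le\tau\le3$, replace $\Theta$ in (10) by
$$\theta=(1-\chi)\theta^-+\chi(\Theta+2\pi).$$
Integrating backward in $\tau$, order by order, gives a formal solution $\widetilde U$ that equals $U$ for $\tau\ge2$. The difference $\widetilde U_j-u_j$ depends only on choices made at orders below $j$. Choose $u_j(a,\cdot)$ so that $\widetilde U_j(a,x,0)=0$.

For $0\le\tau\le1$, the expansions of $\widetilde U(a+\varepsilon\tau,x,\tau)$ and $F^-(a+\varepsilon\tau,x)$ now agree. Indeed, both solve $\gamma_\tau=\varepsilon V[\gamma,e^{i\theta^-}]$ with the same initial value, and this determines their coefficients recursively.

In (ii), do the same at $b$. Use $\tau'=(t-b)/\varepsilon\in[-3,0]$ and
$$\theta=(1-\chi(-\tau'))\theta^++\chi(-\tau')(\Theta(z,\tau')-2\pi).$$
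We must make the terminal coefficient $y=\widetilde U_j(b,\cdot,0)$ vanish. Suppose this has been done at lower orders, and choose $u_j,z_j$ provisionally as above. The series truncated after order $j+1$ solves the evolution equation up to $O(\varepsilon^{j+1})$, together with its $x$-derivatives. Integrating (9) from $a$ to $b$ gives $f_x\cdot y_x=0$.

By (a), any functions $X,Y$ supported near $t=b$ define a solution $w$ of the homogeneous system (4) through
$$w\cdot f_x=X,\quad w\cdot f_t=Y,\quad w\cdot f_{xx}=X_x,\quad 2w\cdot f_{xt}=X_t+Y_x.$$
Since $f_x\cdot y_x=0$, we can choose $X,Y,X_t$ on $t=b$ so that $w(b,\cdot)=-y$. Add $w$ to $u_j$ and adjust $z_j$. This completes the induction.

**Step 4: correction.** Sum the series by Borel's lemma. Glue $F^-,\widetilde U,U$ by cutoffs in $1/2\le\tau\le1$ and $2\le\tau\le3$, where the maps being glued differ negligibly. In (ii), do likewise at $b$. Away from these two boundary layers put $\theta=\Theta$.

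We obtain a moderate family $F$ for which $F_t-V[F,e^{i\theta}]$ is negligible. By (8) and (9), its metric error is negligible. The error vanishes near $t=a$, and in (ii) also near $t=b$.

It remains to check the hypotheses of Lemma 2(1). Call a family *$x$-bounded* if it and each of its pure $x$-derivatives are uniformly bounded. Both $(F-f)/\varepsilon$ and $F_t$ are $x$-bounded. Differentiating the evolution equation gives
$$F_{tt}=\varepsilon^{-1}\rho\,\theta_\tau\,\mathbf n+B,\qquad \mathbf n=\nu(ie^{i\theta}),$$
with $B$ $x$-bounded. The basis $(F_t,F_x,F_{xx},\mathbf n)$ is $x$-bounded, and its determinant is bounded away from zero. Let $\lambda$ be the $\mathbf n$-coefficient of $F_{tt}$ in this basis. It differs negligibly from $F_{tt}\cdot\mathbf n$.

Away from the layers, $\theta_\tau\ge c>0$. In the left layer,
$$\theta_\tau\ge c(\chi+\chi'),\qquad |\theta_{\tau x}|\le C(\chi+\chi'),$$
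$$B\cdot\mathbf n=(F^-_{tt}\cdot\nu_2)|_{t=a}+O(\chi+\varepsilon).$$
The right layer is the same. Where $\chi$ is below a small fixed constant, (b) gives a positive lower bound for $\lambda$. Elsewhere the term $\varepsilon^{-1}\rho\theta_\tau$ dominates. Hence, for small $\varepsilon$,
$$\lambda\ge c'>0,\qquad |\lambda_x|\le C(1+\theta_\tau/\varepsilon)\le C'\lambda.$$
This gives the determinant bound. Expanding $2F_{xt}$ in the same basis shows that $\lambda q$ is $x$-bounded, and that $p,p_0$ are affine in $q$ with $x$-bounded coefficients. So $q,q_x,p_x,p_0$ are uniformly bounded.

Lemmas 1 and 2 with $E_1$ now give (i); taking $l$ large preserves regularity. For (ii), extend by $F^\pm$ and use $E_2$ on $[a-\delta,b+\delta]\times S^1$. By (c), one of the added collars contains a fixed absorbing annulus. ∎

## 4. Constructing subsolutions

**Proposition 4.** Let $f^0:Z\to\mathbb R^4$ be an immersion with
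$$f^0_t\cdot f^0_x=0,\qquad |f^0_t|<A,\qquad |f^0_x|^2=G^2-r^2.$$
Assume that $r$ is smooth, that $r=0$ for $t\le a_0$, and that $r>0$ for $t>a_0$, where $a<a_0<b$. Then there are subsolutions $f^\varepsilon$ that agree with $f^0$ to infinite order on $t=a$ and satisfy, uniformly,
$$f^\varepsilon-f^0=O(\varepsilon),\qquad d(f^\varepsilon-f^0)=r\,\mathbf n^\varepsilon dx+O(\varepsilon),$$
where $\mathbf n^\varepsilon$ is a unit normal field of $f^0$.

*Proof.* Choose an orthonormal normal frame and put $\mathbf n=\cos\phi\,\mathbf n_1+\sin\phi\,\mathbf n_2$. With $\phi=x/\varepsilon$ and $1/\varepsilon\in\mathbb N$, seek a formal solution of $|f_x|^2=G^2$, $f_t\cdot f_x=0$ of the form
$$f=f^0+\sum_{j\ge1}\varepsilon^j\big(r_{j-1}(t,x)\,\mathbf n+u_j(t,x)+T_j(t,x,\phi)\big).$$
Here $r_0=r$, $T_1=0$, and each $T_j$ is tangent to $f^0$ and periodic in $\phi$ with mean zero. The equations hold at order zero. At order $j\ge1$ they prescribe, in terms of earlier choices, the two quantities
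$$(f^0_x+r\mathbf n_\phi)\cdot\partial_xu_j+rr_j+f^0_x\cdot\partial_\phi T_{j+1},$$
$$(f^0_x+r\mathbf n_\phi)\cdot\partial_tu_j+f^0_t\cdot\partial_xu_j+f^0_t\cdot\partial_\phi T_{j+1}.$$
They determine $T_{j+1}$ once their $\phi$-means hold. The mean equations are (4) for $f^0$, with the extra term $rr_j$ in the first equation.

By continuity, $\partial_t|f^0_x|>0$ on $[a,a_1]\times S^1$ for some $a_1>a_0$. Inductively, the known terms vanish for $t\le a_0$. Solve (5) on $[a,a_1]$ with zero initial data and with $|f^0_x|$ in place of $G$. Multiply $\eta$ by a cutoff equal to $1$ near $[a,a_0]$ and to $0$ near $a_1$, and extend it by zero. Redefine $\xi$ on all of $Z$ by integrating the second equation of (5). The defect in the first equation is supported where $r>0$, so a smooth $r_j$ removes it. All the new terms vanish for $t\le a_0$.

A Borel sum has negligible error and satisfies $f_t=f^0_t+O(\varepsilon)$ and $f_{xt}=O(1)$. Lemmas 1 and 2(2) correct it. The asserted estimates hold with $\mathbf n^\varepsilon=\mathbf n_\phi$, and $|f^\varepsilon_t|<A$ for small $\varepsilon$. ∎

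## 5. Proof of Theorem A

Let $(\Sigma,g)$ be the surface and $K$ its curvature. The flat case is trivial, so choose a point $o$ with $K(o)<0$. In geodesic polar coordinates about $o$,
$$g=dt^2+G^2dx^2,\qquad G\ge t,\quad G_t\ge1.$$

### The first disc

**Lemma 5.** Some neighbourhood of $o$ has an isometric embedding in $\mathbb R^4$ that is regular for all small $t>0$.

*Proof.* Regularity means that $\mathrm{II}(\partial_t,\partial_t)$ and $H=\operatorname{tr}\mathrm{II}$ are independent. Consider the graph in $\mathbb C^2$ of
$$\varphi(z)=cz^2+\alpha z^3+\varphi_4(z,\bar z),$$
where $c>0$ and $\varphi_4$ is a homogeneous quartic. Through order two, its curvature is
$$4|\varphi_{z\bar z}|^2-2|\varphi_{zz}|^2-2|\varphi_{\bar z\bar z}|^2$$
plus a quadratic term depending only on $c$. The constant term is $-8c^2$ and the linear term is $-48c\operatorname{Re}(\alpha z)$. The quartic contributes $-8c\operatorname{Re}\partial_z^2\varphi_4$. So we can match the 2-jet of $K$ at $o$.

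Adding $iLz^3\bar z$ to $\varphi_4$, with $L$ real, preserves this jet and adds $12iLz^2$ to $\Delta\varphi_4$. We have
$$H=(0,\Delta\varphi_4)+O(|z|^3),\qquad \mathrm{II}(\partial_t,\partial_t)=(0,2cz^2/|z|^2)+O(|z|).$$
For large $L$ these vectors are independent at all small $z\ne0$. It suffices to find an isometric map with the same 4-jet as this graph.

Let $(y_1,\dots,y_4)$ be the graph parametrized by its normal coordinates $z=z_1+iz_2$, which we identify with those of $g$. The 2-jet of the curvature determines the 4-jet of a metric in normal coordinates. Hence $\sum dy_i^2=g+O(|z|^5)$.

The metric $g'=g-dy_4^2$ has curvature $K'(o)=-4c^2$. The metric $g'-du^2$ is flat exactly when $u$ satisfies Darboux's equation
$$\det\nolimits_{g'}\nabla^2u=K'(1-|\nabla u|^2).$$
The function $y_3$ satisfies it up to $O(|z|^3)$. At the 2-jet of $y_3$ the equation is strictly hyperbolic, and the line $z_2=0$ is noncharacteristic because $\partial_1^2y_3(o)=2c$. The local existence theorem for strictly hyperbolic equations gives a smooth solution $u$ with the Cauchy data of $y_3$ on that line. Comparing Taylor coefficients gives $u=y_3+O(|z|^5)$.

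The flat metric $g'-du^2=dy_1^2+dy_2^2+O(|z|^5)$ has Euclidean coordinates $\tilde y_i=y_i+O(|z|^5)$, $i=1,2$. The required map is $(\tilde y_1,\tilde y_2,u,y_4)$. ∎

### Preserving injectivity

Below, *piecewise smooth* means continuous, and smooth on each side of one circle $t=a$.

**Lemma 6.** Let $\Psi:\Sigma\to\mathbb R^4$ be continuous, proper and injective. Let piecewise smooth maps $\Psi_j$ converge uniformly to $\Psi$ and equal $\Psi$ outside a fixed compact set. Suppose every point has a convex coordinate neighbourhood and a linear map $\pi:\mathbb R^4\to\mathbb R^2$ with $|d(\pi\Psi_j)-I|\le1/2$ on that neighbourhood for all large $j$. Then, for large $j$, $\Psi_j$ is proper, injective, and an immersion on each piece.

*Proof.* The maps $\pi\Psi_j$ are injective on these neighbourhoods. Suppose $\Psi_j(y_j)=\Psi_j(y_j')$ with $y_j\ne y_j'$ for infinitely many $j$. One of the two points lies in the fixed compact set, so both stay in a compact set by properness. Along a subsequence they converge, and the limits coincide because $\Psi$ is injective. This is a contradiction. The other assertions follow by compactness. ∎

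At a point where $\Psi$ is isometric or a subsolution, we use
$$\pi_0(y)=\big(-y\cdot\mathbf k/(GG_t),\ y\cdot\Psi_x/G^2\big),$$
with $\mathbf k$ as in §3. This map kills $P$, and $\pi_0\,d\Psi=I$ at the point by (1). It depends only on the curve $\Psi(t,\cdot)$, so it serves on both sides of a crease.

### The induction

We construct smooth proper embeddings $\Psi_m:\Sigma\to\mathbb R^4$ and radii $t_m$ such that:

* $\Psi_m$ is isometric near $\{t\le t_m\}$ and regular on $t=t_m$;
* $|\Psi_m|>m$ on $\{t\ge t_m\}$;
* $t_{m+1}\ge t_m+1$, $\Psi_{m+1}=\Psi_m$ on $\{t\le t_m\}$, and $|\Psi_{m+1}|>m$ on $\{t\ge t_m\}$.

The limit is then a proper injective isometric immersion, which proves Theorem A.

A small disc from Lemma 5 is a graph over its tangent plane. Extend it to an entire graph and translate it off the origin. This gives $\Psi_0$.

Given $\Psi=\Psi_m$, put $a=t_m$. Each perturbation below has compact support and can be taken arbitrarily small in $C^0$. It therefore preserves the strict lower bounds on distance from the origin.

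**Step 1: make a crease.** Solve $\gamma_t=V_0[\gamma]$, $\gamma(a,\cdot)=\Psi(a,\cdot)$, as a formal power series in $t-a$. Take a smooth $\gamma$ with that Taylor series. By (8) and (9), the error $(G^2,0)-(|\gamma_x|^2,\gamma_x\cdot\gamma_t)$ vanishes to infinite order on $t=a$.

Let $\beta$ be a compactly supported cutoff equal to $1$ near $0$. The error multiplied by $\beta((t-a)/\varepsilon)$ is negligible. By Lemmas 1 and 2(3), we can change $\gamma$, keeping its Taylor series, so that the error vanishes for $t\ge a$ near $a$. Regularity of $\Psi$ gives $|V_0|<1$ on $t=a$. So $\gamma$ is a subsolution near that circle.

Put $\Psi^1=\Psi$ for $t\le a$, and
$$\Psi^1=\Psi+\beta((t-a)/\delta)(\gamma-\Psi)\qquad(t\ge a).$$
On $t=a$ we have $\gamma_t-\Psi_t\in P$. Hence $d(\Psi^1-\Psi)$ is bounded and takes values in $P$ up to $O(\delta)$. Lemma 6 applies as $\delta\to0$, using $\pi_0$ along the crease. Fix a small $\delta$. Then $\Psi^1$ is a subsolution on some $[a,a_1]\times S^1$.

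**Step 2: reparametrize.** On $\{t\ge a\}$, relabel $x$ so that it is constant on the orthogonal trajectories of the circles $t=\text{const}$ in the induced metric. This makes $\Psi^1_t\cdot\Psi^1_x=0$ and changes nothing for $t\le a_1$. Choose $s>a_1+1$ with $|\Psi^1|>m+1$ on $\{t\ge s\}$, and choose $a_0\in(a,a_1)$.

Choose a diffeomorphism $\psi$ of $[a,\infty)$, with $0<\psi'\le1$, and a number $b$ as follows.

* Let $\psi(t)=t$ for $t\le a_0$, and $\psi(t)=t-e^{-1/(t-a_0)}$ just after $a_0$.
* Keep $\psi<a_1$ until $\min_xG(t,x)$ exceeds the maximum of $|\Psi^1_x|$ on $[a,s+1]\times S^1$. This is possible because $G\ge t$.
* Then let $\psi$ increase so slowly that $\psi'(t)|\Psi^1_t(\psi(t),x)|<1$ up to $t=b$, with $\psi(b-3)=s$ and $\psi(b)\le s+1$.

Put $\Psi^2(t,x)=\Psi^1(\psi(t),x)$ for $t\ge a$, and $\Psi^2=\Psi$ for $t\le a$. Then $\Psi^2$ satisfies the hypotheses of Proposition 4 on $[a,b]\times S^1$. In particular $r$ is smooth, because just after $a_0$ the function $r^2=G(t,x)^2-G(\psi(t),x)^2$ is $e^{-1/(t-a_0)}$ times a smooth positive function.

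**Step 3: lengthen the circles.** Take $f^\varepsilon$ from Proposition 4. For $t\ge a$, put $\Psi^3=\Psi^2+\chi(t)(f^\varepsilon-\Psi^2)$, where $\chi=1$ for $t\le b-1$ and $\chi=0$ near $b$ and beyond. Leave $\{t\le a\}$ unchanged.

Lemma 6 applies. Off the crease, use the left inverse of $d\Psi^2$ that kills the normal plane. Along the crease use $\pi_0$, noting that $r=0$ nearby. Fix a small $\varepsilon$. Then $\Psi^3$ is proper and injective, and it is a subsolution on $[a,b-1]\times S^1$.

**Step 4: make it isometric.** Apply Proposition 3(i) on $[a,b-1]\times S^1$, with $f=\Psi^3$ and $F^-=\Psi$. For $t\ge a$, put $\Psi^4=\Psi^3+\chi(t)(F^\varepsilon-\Psi^3)$, where now $\chi=1$ for $t\le b-2$ and $\chi=0$ near $b-1$ and beyond. Extended by $\Psi$, this map is smooth across $t=a$.

The difference $F^\varepsilon_t-f_t$ is bounded. By (1) and the convergence of the $x$-derivatives, its scalar products with $f_x$ and $f_{xx}$ tend uniformly to zero. So $d(\Psi^4-\Psi^3)$ is bounded and takes values in $P$ up to $o(1)$. Lemma 6, with $\pi_0$, shows that $\Psi^4$ is a proper embedding for small $\varepsilon$.

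Set $\Psi_{m+1}=\Psi^4$ and $t_{m+1}=b-3$. ∎

## 6. Proof of Theorem B

Fix $\ell=1/(4n)$ and a sufficiently small $\eta>0$. We first consider metrics
$$A(t)^2dt^2+e^{2t}dx^2,\qquad 1/2\le A\le1.$$
The positive integers $M,N$ below satisfy $e^t/M\le\eta$ and $e^t/N\le\eta$ at all times considered.

### Strips

Let $s$ be an integer with $|s|\le M$. Let $\zeta(\sigma)$ be a unit-speed curve in $\mathbb C$ with $|\zeta|\le\eta$ and $|s\zeta|\le e^t/2$. Dots denote $\sigma$-derivatives. The map
$$F=\big(w(t)e^{iMx},\ \zeta(\sigma(t))e^{isx}\big)\in\mathbb C^2$$
is isometric exactly when
$$M^2|w|^2+s^2|\zeta|^2=e^{2t},\qquad M\operatorname{Im}(\bar ww')+s\sigma'\operatorname{Im}(\bar\zeta\dot\zeta)=0,\qquad |w'|^2+\sigma'^2=A^2.$$
The first two equations determine $|w|$, make $w'/w$ affine in $\sigma'$, and give $|w'|\le2\eta+|\sigma'|$. The third then has exactly one positive root $\sigma'$. This root is simple, and $\sigma'\ge1/4-\eta\ge1/5$.

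So every such curve $\zeta$ gives an isometric map, by solving an ordinary differential equation. We call it a **strip of type $(M,s)$**. We allow the two planes to be exchanged, and each of them to be rotated or reflected. In particular, a strip of type $(M,s)$ is also of type $(M,-s)$.

A **node** is a time at which $\zeta=0$. At a node, $P=0\times\mathbb C$, and the $P$-component of $F_t$ is $\sigma'\dot\zeta e^{isx}$. Let $\kappa$ be the curvature of $\zeta$ and put $\mathbf n=(0,i\dot\zeta e^{isx})$. Then
$$F_{tt}\cdot\mathbf n=\sigma'^2\kappa,\qquad F_{xt}\cdot\mathbf n=s\sigma'.$$
Thus the node is regular if $\kappa\ne0$, and then $q=2s/(\sigma'\kappa)$.

*If $s\ne0$, a node can be made absorbing, with either sign of $\kappa$.* The differential equations involve $\zeta$ only through $|\zeta|^2$ and $\bar\zeta\dot\zeta$. So at a node, $w,w',w'',\sigma',\sigma''$ are independent of $\kappa$ and $\dot\kappa$, up to a constant phase of $w$. Hence $p$ is affine in $q$ with coefficients independent of $\kappa$, and $pq\to0$ as $|\kappa|\to\infty$. The quantity $\dot\kappa$ enters $\mu$ only through the term $\sigma'^3\dot\kappa\,\mathbf n$ of $F_{ttt}$. Differentiating Cramer's formula for $q$ gives
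$$\mu=-2s\dot\kappa/\kappa^2+(\text{terms independent of }\dot\kappa).$$
By symmetry, all these coefficients are independent of $x$. It suffices to take $|\kappa|$ large and then $|\dot\kappa|$ large. The choices can be made uniformly for node times in a compact interval.

### Changing type

Suppose a strip $F^-$ of type $(M,s)$ has a regular node at $t=a$. Let $\dot\zeta=\omega$ there, and let $w(a)=\alpha e^a/M$ with $|\alpha|=1$. Put $b=a+\ell$ and $\phi=\pi(t-a)/(2\ell)$. Define
$$e_1=(\alpha e^{iMx},0),\qquad e_2=(0,e^{iNx}),\qquad f=e^t\Big(\frac{\cos\phi}{M}e_1+\frac{\sin\phi}{N}e_2\Big).$$
We have $|f_x|=e^t$, $f_t\cdot f_x=0$ and $|f_t|\le\eta(1+\pi/(2\ell))<1/2$. So $f$ is a subsolution.

On $t=b$, the vectors $f_x,f_{xx}$ span the second plane, and the first components of $f_t,f_{xt}$ span the first plane. Thus condition (a) of Proposition 3 holds.

An orthonormal frame of $P$ is
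$$\mathbf b_1=\frac{-N\sin\phi\,e_1+M\cos\phi\,e_2}{\sqrt{N^2\sin^2\phi+M^2\cos^2\phi}},\qquad \mathbf b_2=-\sin\phi\,ie_1+\cos\phi\,ie_2.$$
With $\vartheta=(s-N)x+\arg\omega$, put
$$\nu_1=\cos\vartheta\,\mathbf b_1+\sin\vartheta\,\mathbf b_2,\qquad \nu_2=\operatorname{sgn}(\kappa)(-\sin\vartheta\,\mathbf b_1+\cos\vartheta\,\mathbf b_2).$$
Then $\nu_2=\operatorname{sgn}(\kappa)\,i\nu_1$ at both ends, and
$$\nu_1|_{t=a}=(0,\omega e^{isx}),\qquad \nu_1|_{t=b}=(-\alpha\omega e^{is'x},0),\qquad s'=M+s-N.$$

Assume $|s'|\le N$. Let $F^+$ be a strip of type $(N,s')$, with the planes exchanged and with $w(b)=e^b/N$. Give it a node at $b$ with tangent $-\alpha\omega$ and with curvature of the same sign as $\kappa$. Then condition (b) holds. If either node is absorbing, Proposition 3(ii) gives a smooth isometric transition
$$(M,s)\longrightarrow(N,\ M+s-N). \tag{11}$$

### Tripling the frequency

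Start with a strip of type $(m,0)$ and proceed as follows.

1. Continue $\zeta$ along a short arc to a regular node.
2. Apply (11) to reach type $(2m,-m)$, choosing the new node to be absorbing.
3. Continue the new curve along a short loop to a second absorbing node.
4. Regard this strip as having type $(2m,m)$, and apply (11) to reach type $(3m,0)$.

Choose the connecting arcs first and the collar widths $\delta$ in Proposition 3 afterwards, so that the two transitions do not overlap.

The planes have been exchanged twice. So, up to a rotation or reflection of the first plane, we have passed isometrically from a map $(e^te^{imx}/m,\ c(t))$ to a map $(e^te^{3imx}/(3m),\ \tilde c(t))$. For small $\eta$ and short arcs, this takes a time between $2\ell$ and $4\ell$. The image stays within $4\eta$ of the origin.

### Superposition

Write the metric of $\mathbb H^n$ as $dt^2+e^{2t}\sum_{j=1}^{n-1}dx_j^2$. The map
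$$\Big(\frac{e^t}{m_1}e^{im_1x_1},\ \dots,\ \frac{e^t}{m_{n-1}}e^{im_{n-1}x_{n-1}},\ c(t)\Big)\in\mathbb C^n \tag{12}$$
is isometric when $|c'|^2=1-\sum_je^{2t}/m_j^2$. This remains true after rotating or reflecting any coordinate plane.

Choose an integer $m\ge e/\eta$. For $t\le0$, use (12) with all $m_j=m$ and with $c$ running around the circle $|c|=\eta/2$.

For $t\ge0$, triple $m_1,\dots,m_{n-1}$ in turn, and repeat this round forever. To triple $m_j$, apply the preceding construction in the $j$th and the last coordinate planes, with $x=x_j$ and
$$A^2=1-\sum_{k\ne j}e^{2t}/m_k^2.$$
The other coordinates keep the form (12). They contribute $(1-A^2)dt^2+e^{2t}\sum_{k\ne j}dx_k^2$, so the total map is isometric. After each tripling it again has the form (12).

Each round takes a time between $2(n-1)\ell$ and $1$. Hence the rounds are locally finite and cover $t\ge0$. During round $k=0,1,\dots$ we have $t\le k+1$ and $m_j\ge3^km$. Since $e<3$,
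$$e^t/m_j\le e^{k+1}/(3^km)\le\eta.$$
Thus all the smallness conditions persist, including $A\ge1/2$.

We obtain a smooth isometric immersion of all of $\mathbb H^n$ into the ball of radius $(n+2)\eta$ in $\mathbb R^{2n}$. As $\eta$ can be arbitrarily small, Theorem B follows. ∎

## References

1. D. Blanuša, *Über die Einbettung hyperbolischer Räume in euklidische Räume*, Monatsh. Math. 59 (1955).
2. J. Clelland, T. Ivey, N. Tehseen, P. Vassiliou, *Isometric embedding and Darboux integrability*, arXiv:1801.00241.
3. M. Gromov, *Partial Differential Relations*, Springer, 1986.
4. R. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).
5. W. Henke, *Isometrische Immersionen des n-dim. hyperbolischen Raumes $H^n$ in $E^{4n-3}$*, Manuscripta Math. 34 (1981).
6. W. Henke, W. Nettekoven, *The hyperbolic n-space as a graph in Euclidean (6n−6)-space*, Manuscripta Math. 59 (1987).
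7. L. Jorge, D. Koutroufiotis, *An estimate for the curvature of bounded submanifolds*, Amer. J. Math. 103 (1981).
8. H. Mirandola, F. Vitório, *Global isometric embeddings of multiple warped product metrics into quadrics*, arXiv:1210.1812.
9. J. Moser, *A new technique for the construction of solutions of nonlinear differential equations*, Proc. Nat. Acad. Sci. USA 47 (1961).
10. J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).
11. È. G. Poznyak, *Isometric immersions of two-dimensional Riemannian metrics in Euclidean space*, Russian Math. Surveys 28 (1973).
12. È. R. Rozendorn, *A realization of the metric $ds^2=du^2+f^2(u)dv^2$ in five-dimensional Euclidean space*, Dokl. Akad. Nauk Armyan. SSR 30 (1960).
13. I. Kh. Sabitov, *Isometric immersions of the Lobachevskii plane in $E^4$*, Siberian Math. J. 30 (1989).
14. *Submanifolds of constant negative curvature: a generalization of Hilbert's theorem*, preprint, arXiv:2512.00973.
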